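\documentclass[10pt]{article}
\usepackage{geometry,amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb C}
\def\CC{\mathcal C}
\def\P{\mathscr P}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\QED{\hfill$\blacksquare$\par\medskip}

\begin{document}
\begin{center}
{\Large\bf Free energy and degenerate moduli for\\ non-Hermitian orthogonality on Riemann surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the moment determinants $D_n$ of non-Hermitian orthogonality on a compact Riemann surface of any genus, with a meromorphic weight and an optional varying exponential factor. We prove that $N^{-2}\log|D_N|$ converges, for almost every value of the parameters and in $L^1_{loc}$, to a free energy $F$ defined by $S$-curves. Nothing is assumed about reality, the number of cuts or the regularity of the equilibrium measure. As a consequence the divisors of $D_N$ in parameter space equidistribute according to $\d\d^cF$. In genus zero this gives the free energy and the density of Lee--Yang zeros of the complex one-matrix model in all of its phases. In genus one it answers a question of Bertola for meromorphic weights: on a non-real elliptic curve the zeros of the orthogonal sections concentrate on a finite graph. For the flat weight, the moduli $\tau$ at which orthogonality degenerates fill an explicit union of half-disks.
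\end{abstract}

\tableofcontents

\section{Introduction}
Orthogonal polynomials are governed by their moment determinants $D_n$. The monic polynomial of degree $n$ is uniquely defined when $D_n\neq0$, and its squared norm is $h_n=D_{n+1}/D_n$. Moreover $D_n$ is both a tau function and the partition function of a matrix model. For a positive weight its growth is given by potential theory \cite{Joh}. For a complex weight on a contour it is an oscillatory integral, it can vanish, and much less is known.

Bertola \cite{BPade} carried these notions to compact Riemann surfaces, with sections of line bundles in place of polynomials. In \cite{BEll} he found their strong asymptotics on a real elliptic curve with a fixed positive weight. Among the problems left open there are curves without a real structure, weights that vary with the degree, and higher genus. For non-real elliptic curves he noted that $D_n$ may vanish, and asked whether the zeros of the sections fill an open set. Later work has developed the relevant potential theory \cite{BGK,BCheb}, the link with Painlev\'e equations \cite{DLR}, and the asymptotics on particular spectral curves \cite{Kui,Alves}.

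The growth of $D_n$ is a problem already in genus zero. There the zeros of the polynomials are described by the $S$-curves of Stahl and Gonchar--Rakhmanov \cite{Stahl,GR}, which exist for every polynomial potential \cite{KS}. It has been expected since David \cite{David} that the same curves give the free energy in every phase, with theta-function oscillations at lower order \cite{BDE}. To our knowledge this has been proved only under restrictions, such as the one-cut regime \cite{BDY,GKL}, or for special tau functions such as the Yablonskii--Vorob'ev polynomials \cite{BM,BB}. Strong asymptotics of the polynomials are available in regular multi-cut regimes \cite{BMo}.

The difficulty is the lower bound. It cannot hold at every parameter, because $D_n$ has zeros. Steepest descent needs a regular $g$-function and must stay away from a theta divisor, whereas $D_n$ is a product of norms over all lower degrees.

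We obtain the free energy in all genera and all phases by another route. It rests on two properties of the Wronskian $W_n$ of the orthogonal section and its Cauchy transform.
\begin{enumerate}
\item At \emph{every} parameter, $\log|h_n|$ differs from its expected value by at most $\log(\|W_n\|/|h_n|)+o(N)$.
\item The Wronskian is essentially the differential of $h_n$ with respect to the parameters.
\end{enumerate}
Thus the error is controlled by the \emph{logarithmic derivative} of a meromorphic function of the parameters. As in Nevanlinna theory, this is negligible outside a small set.

Several ingredients are borrowed. The use of the Wronskian and of the resulting differential equation goes back to Laguerre and Nuttall; see \cite{MFRS}. Passing to subharmonic limits is the method of Azarin and of Eremenko--Sodin \cite{Az,ES}. Our uniqueness argument is the usual one for harmonic maps to trees \cite{GS}, whose role in WKB problems is explained in \cite{KNPS}. The formula for $\d h_n$ is a Schiffer-type variation.

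\subsection{Description of setup and results}
Let $\CC$ be a compact Riemann surface of genus $g\geq0$ with canonical bundle $\mathcal K$, a point $\infty$, and a local coordinate $1/z$ vanishing there. The orthogonality is specified by three further objects.
\begin{itemize}
\item[-] A line bundle $L$ of degree $g-1$ and a nonzero meromorphic section $\omega$ of $\mathcal K\otimes L^{-2}$, the \emph{weight}. Its zeros and poles in $\CC\setminus\{\infty\}$ are $p_1,\dots,p_r$. Near $\infty$ we fix a frame $\epsilon$ of $L$ with $\epsilon^2\omega=z^m\d z$, $m\in\mathbb Z$.
\item[-] A \emph{potential} $V=t_1z+\dots+t_dz^d$ with $t_d\ne0$, or $V=0$ and $d=0$. For $d\geq1$ the sectors at $\infty$ where $\Re(t_dz^d)>0$ are the \emph{valleys}, and those where it is negative are the \emph{hills}.
\item[-] A \emph{contour} $\gamma$. This is a piecewise smooth chain with complex multiplicities that avoids the $p_j$ and has no boundary in $\CC\setminus\{\infty\}$. Near $\infty$ it consists of rays inside the valleys; for $d=0$ it avoids $\infty$.
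\end{itemize}
\begin{assumption}\label{nontrivial}
The contour has nonzero intersection number with some closed curve, or with some path that begins and ends at $\infty$ in hills.
\end{assumption}

For a positive integer $N$, let $\P_n$ be the space of holomorphic sections of $L$ on $\CC\setminus\{\infty\}$ of the form $\e^{-NV/2}\,O(z^{n+1})\,\epsilon$ near $\infty$. Thus $\P_n=H^0(L_N((n+1)\infty))$ for a line bundle $L_N$ of degree $g-1$. If $H^0(L_N)=0$, then $\P_n$ has a basis of \emph{monic} sections $\sigma_k=\e^{-NV/2}z^{k+1}(1+O(1/z))\epsilon$, $0\le k\le n$. We set
\be
D_n=\det\Big[\int_\gamma\sigma_j\sigma_k\,\omega\Big]_{j,k=0}^{n-1},\qquad D_0=1 .
\ee
If $D_n\ne0$ there is a unique monic $\pi_n\in\P_n$ orthogonal to $\P_{n-1}$, and $h_n:=\int_\gamma\pi_n^2\omega=D_{n+1}/D_n$.

For $g=0$ and $\sigma_k=z^k\e^{-NV/2}\sqrt{\d z}$ these are the Hankel determinants of $\e^{-NV}\d z$. For $V=0$, $L=\mathcal O(\mathscr D-\infty)$ and a meromorphic differential $\omega$, they are the determinants of \cite{BPade,BEll}. If $V$ is the polar part of a meromorphic function on $\CC$, we have the scaling regime proposed in \cite{BEll}. For general $V$ the sections are of Baker--Akhiezer type.

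We now define the analogue of the $g$-function. Let $\Lambda\subset\C$ be the additive group generated by the multiplicities of $\gamma$. Take copies of $\CC\setminus(\gamma\cup\{\infty\})$ labelled by $c\in\Lambda$, and glue them along $\gamma$, shifting the label by the multiplicity. This gives an unramified covering $\widetilde\CC$ of $\CC\setminus\{\infty\}$. The sheet $c=0$ is called \emph{principal}.

\begin{definition}\label{defS}
An \emph{$S$-potential of mass $s>0$} is a continuous subharmonic function $u$ on $\CC\setminus\{\infty\}$ with the following properties.
\begin{enumerate}
\item $u=-\Re V+2s\log|z|+O(1)$ at $\infty$, and $(\partial u)^2$ agrees almost everywhere with a holomorphic quadratic differential $q$ on $\CC\setminus\{\infty\}$.
\item Over $\{u>0\}$ the covering has a continuous section $\Sigma$, which is principal near $\infty$. The function $v$ that equals $-u$ on $\Sigma$ and $|u|$ elsewhere is subharmonic on $\widetilde\CC$.
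\end{enumerate}
\end{definition}
Wherever $u\neq0$, and also near $\infty$, there is a sheet on which $v=-u$. So $u$ is harmonic there, and
\be\label{robin}
u=-\Re V+2s\log|z|+\ell(s)+o(1),\qquad z\to\infty .
\ee
The measure $\mu_s=\Delta u/4\pi$ has mass $s$ and compact support in $\{u=0\}$. In the plane it is the equilibrium measure of an $S$-curve, and $\ell(s)$ is the equilibrium constant (Appendix \ref{app}).

\paragraph{Results.} The first theorem holds for every choice of data. For ordinary polynomials it is in substance the result of \cite{GR,KS}.
\begin{theorem}\label{thmzeros}
For every $s\in(0,1]$ there is exactly one $S$-potential $u_s$ of mass $s$. The support of $\mu_s$ is a finite union of analytic arcs along which $q<0$, and $\ell(s)$ is bounded and continuous.

Let $N\to\infty$ with $n\le N$ and $n/N\to s$, and let $\pi\in\P_n$ be any nonzero section orthogonal to $\P_{n-1}$. Then $N^{-1}\sum_{\pi(x)=0}\delta_x\to\mu_s$ weakly.
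\end{theorem}
The \emph{free energy} of the data is
\be
F=-\int_0^1\ell(s)\,\d s .
\ee
If $V=0$, then $u_s$ is $2s$ times the Green function of the complement of a graph. In that case $F$ is the logarithm of the capacity of this graph in the coordinate $z$.

To state the main theorem we let the data vary.
\begin{assumption}\label{complete}
The data $(\CC,\infty,z,L,\omega,\epsilon)$ depend holomorphically on a point of a connected manifold $\mathcal M$. The marked points stay distinct, and the orders of $\omega$ at them are constant. The Kodaira--Spencer map of the pointed curve $(\CC;\infty,p_1,\dots,p_r)$ is everywhere onto. If $d=0$, then $H^0(L)=0$ for some member of the family.
\end{assumption}
The Kodaira--Spencer condition can always be met: take a versal deformation of the pointed curve, and continue $L$ as a square root of $\mathcal K(-\mathrm{div}\,\omega)$. The parameter space $\mathfrak B$ is the product of $\mathcal M$ with a domain of coefficients $(t_1,\dots,t_d)$, $t_d\neq0$. The contour follows the parameters continuously. Our statements are local, so we may take $\mathfrak B$ simply connected. Then $D_n$ is meromorphic on $\mathfrak B$, with poles only where $H^0(L_N)\neq0$.

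\begin{theorem}[Main theorem]\label{main}
Under Assumptions \ref{nontrivial} and \ref{complete} the following hold.
\begin{enumerate}
\item At almost every point of $\mathfrak B$, the determinants $D_0,\dots,D_{N+1}$ are finite and nonzero for all large $N$. Moreover $N^{-1}\log|h_n|\to-\ell(s)$ whenever $n\le N$ and $n/N\to s\in(0,1]$.
\item $N^{-2}\log|D_N|\to F$ almost everywhere and in $L^1_{loc}(\mathfrak B)$.
\item $N^{-2}[\mathrm{div}\,D_N]\to\d\d^cF$ in the sense of currents.
\end{enumerate}
\end{theorem}
For the matrix model $\mathcal M$ is a point and $D_N$ has no poles. Part 3 then gives the limiting density of the Lee--Yang zeros, and part 2 takes the following form.
\begin{corollary}\label{cormatrix}
Let $d\ge2$ and let $\gamma\subset\C$ be an arc joining two different valleys. For almost every $(t_1,\dots,t_d)$, and in $L^1_{loc}$,
\be\label{maxmin}
\frac1{N^2}\log\Big|\int_{\gamma^N}\prod_{j<k}(x_j-x_k)^2\prod_j\e^{-NV(x_j)}\d x_j\Big|\ \longrightarrow\ -\max_{\gamma'}\min_\mu I(\mu),
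\ee
where $I(\mu)=\iint\log|x-y|^{-1}\d\mu\,\d\mu+\int\Re V\d\mu$. Here $\gamma'$ runs over the contours joining the same two valleys, and $\mu$ over the probability measures on $\gamma'$.
\end{corollary}

\subsubsection{Non-real elliptic curves}
Take the flat weight of \cite{BEll}, but with arbitrary $\tau$ in the upper half-plane. Thus $\CC=\C/(\mathbb Z+\tau\mathbb Z)$, $z=1/p$, $V=0$, $\omega=\d p$ and $L=\mathcal O(\mathscr D-\infty)$. The contour is homologous to $[\frac\tau2,\frac\tau2+1]$, and the parameters are $\tau$ and the point $\mathscr D\neq0$. Put $e_1=\wp(\frac12)$, $e_2=\wp(\frac{1+\tau}2)$, $e_3=\wp(\frac\tau2)$, and
\be
\mathbb D=\bigcup_{k\in\mathbb Z}\Big\{\Im\tau>0,\ \big|\tau-k-\tfrac12\big|<\tfrac12\Big\}.
\ee
\begin{corollary}\label{corell}
If $\tau\notin\overline{\mathbb D}$, the zeros of $\pi_n$ equidistribute on the closed curve $\wp^{-1}([e_2,e_3])$, and $F=\frac12\log\frac{|e_2-e_3|}4$.

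If $\tau\in\mathbb D$ and the $e_j$ are not collinear, the zeros equidistribute on $\wp^{-1}(T)$, where $T$ is the continuum of least capacity containing $e_1,e_2,e_3$. In this case $F=\frac12\log\mathrm{cap}\,T$. In both cases equidistribution refers to harmonic measure from $p=0$.

The limit of $n^{-2}[\mathrm{div}\,D_n]$ is a positive current whose support is exactly $\{\tau\in\overline{\mathbb D}\}$.
\end{corollary}
So it is not the zeros of the sections that fill an open set, but the moduli for which $D_n=0$. The same half-disks appear in the work of Chen and Lin \cite{CL} on the zeros of $E_2'(\tau)$, which is a constant multiple of the moment determinant of $1,\wp$.

\begin{remark}
``Almost every'' cannot be replaced by ``every'' in Theorem \ref{main}. In the example above, the open set $\bigcup_{N\ge N_0}\{|D_N|<\e^{-N^3}\}$ is dense in $\{\tau\in\mathbb D\}$ for each $N_0$. By Baire's theorem, $\liminf N^{-2}\log|D_N|=-\infty$ on a residual subset.
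\end{remark}

\paragraph{Notations.}
\begin{itemize}
\item[-] $C$ denotes constants that are independent of $n$ and $N$. Always $n\le N$, unless stated otherwise.
\item[-] $\partial$ is the Wirtinger derivative, and $\d\d^c=\frac i\pi\partial\bar\partial$.
\item[-] Sections are measured in fixed smooth metrics. The norm $\|\pi\|$ is the supremum over $\CC\setminus\{|z|>r_0\}$, where $r_0$ is large and fixed.
\item[-] $\mathcal Q=H^0\big(\mathcal K^2((d+2)\infty+p_1+\dots+p_r)\big)$, with any norm $\|\cdot\|$.
\end{itemize}

\section{The determinants and their variation}
\subsection{Upper bounds}
We work over a small ball in $\mathfrak B$ and use the standard formulas of \cite{Fay}. Let $\Omega$ be the period matrix, $\theta$ the Riemann theta function and $E$ the prime form. Let $\mathcal V=V+O(1/z)$ be the Abelian integral with vanishing $a$-periods and no other pole. The bundle $L_N$ corresponds to a point $\mathbf e=\mathbf e_0+N\sum_kt_kU_k$ of the Jacobian. Put
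\be
\vartheta=\theta(\mathbf e),\qquad\|\vartheta\|=|\vartheta|\exp\big(-\pi\,\Im\mathbf e\cdot(\Im\Omega)^{-1}\Im\mathbf e\big),
\ee
with $\vartheta=1$ if $g=0$. Then $\|\vartheta\|$ is a continuous function on the Jacobian, and it vanishes exactly when $H^0(L_N)\ne0$. The Cauchy kernel of $L_N$ is
\be\label{kernel}
\frac{\chi(x)}{\chi(x')}\,\e^{-\frac N2(\mathcal V(x)-\mathcal V(x'))}\,\frac{\theta(x-x'+\mathbf e)}{\vartheta\,E(x,x')} .
\ee
Here $\chi$ is a nonvanishing multiplier, independent of $N$ and holomorphic in the parameters. The confluent form of Fay's identity reads
\be\label{fay}
\det\big[\sigma_{j-1}(x_k)\big]_{j,k=1}^n=\pm\frac{\theta\big(\mathbf e+\sum_k(x_k-\infty)\big)}{\vartheta}\prod_{j<k}E(x_j,x_k)\prod_k\frac{\chi(x_k)\,\e^{-N\mathcal V(x_k)/2}}{\chi(\infty)\,E(x_k,\infty)^n}.
\ee

\begin{lemma}\label{lemtau}
The functions $T_n=\vartheta^2D_n$ are holomorphic, and $\log|T_n|\le CN^2$ locally uniformly for $n\le N+1$. On a compact set of parameters, the subset where $\|\vartheta\|<\e^{-N}$ has measure at most $C\e^{-\eta N}$ for some $\eta>0$.
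\end{lemma}
{\bf Proof.} By the Andr\'eief identity, $T_n$ is $1/n!$ times the integral over $\gamma^n$ of the square of $\vartheta\det[\sigma_{j-1}(x_k)]$ against $\prod_k\omega(x_k)$. In \eqref{fay} the theta function has an argument of size $O(N)$, and the product over $j<k$ has $O(N^2)$ bounded factors. Each remaining integral is at most $\e^{CN}$, since $\e^{-NV}$ dominates $|z|^{2n+C}$ on the rays. This proves the first claim.

If $d=0$, then $\vartheta$ is a fixed nonzero holomorphic function, and the second claim is clear.

Let $d\ge1$ and $g\geq1$. For any $\mathbf e$, the function $\xi\mapsto\theta(\mathbf e+\xi U_1)$ is not identically zero. Otherwise there would be a local holomorphic family of nonzero sections of the corresponding bundles, with exponential factor $\e^{-\xi z/2}$. Its $\xi$-derivatives of orders $0,\dots,g$ have distinct orders at $\infty$. They would give $g+1$ independent sections of a bundle of degree $2g-1$, which is impossible.

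By compactness of the Jacobian and Weierstrass preparation, some power $\|\vartheta\|^{-\eta}$ therefore has a uniformly bounded integral over $|\xi|\le1$. Covering the range of $t_1$ by $O(N^2)$ disks of radius $1/N$, we find that $\|\vartheta\|^{-\eta}$ is bounded in $L^1_{loc}(\mathfrak B)$, uniformly in $N$. Markov's inequality concludes the proof. \QED

\subsection{The Wronskian}
Fix the data, and let $\pi\in\P_n$ be nonzero and orthogonal to $\P_{n-1}$. There is a holomorphic section $R$ of $\mathcal K\otimes L^{-1}$ off $\gamma\cup\{\infty\}$, whose jump across $\gamma$ is $\pi\omega$ times the multiplicity, such that near $\infty$
\be\label{AB}
\pi=\e^{-NV/2}A(z)\,\epsilon,\qquad R=\e^{NV/2}B(z)\,\epsilon^{-1}\d z,\qquad A=O(z^{n+1}),\quad B=O(z^{-n-2}).
\ee
Indeed, the obstruction lies in $H^1(\mathcal K\otimes L_N^{-1}(-n\infty))=\P_{n-1}^*$. It is the functional $\sigma\mapsto\int_\gamma\sigma\pi\omega$, which vanishes. The rays can first be removed by a Cauchy integral in $z$. This also shows that $B$ has a differentiable asymptotic expansion in $1/z$, uniformly in all directions.

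Let $\sigma$ be holomorphic off $\infty$, and of the form $\e^{-NV/2}O(z^k)\epsilon$ for some $k$. The residue theorem gives
\be\label{res}
\kappa\int_\gamma\sigma\pi\omega=\text{the coefficient of $z^{-1}\d z$ in }\sigma R,
\ee
where $\kappa=\pm1/(2\pi i)$ is a fixed constant. In particular, if $\pi=\lambda\pi_n$, then
\be\label{leading}
z^{-n-1}A\to\lambda,\qquad z^{n+2}B\to\kappa\lambda h_n\qquad(z\to\infty).
\ee

The quotient $R/(\pi\omega)$ jumps by the multiplicity of $\gamma$. It therefore extends from the principal sheet to a meromorphic function $G$ on $\widetilde\CC$, whose values on any two sheets differ by a nonzero constant. The \emph{Wronskian} is the single-valued quadratic differential
\be
W=\pi^2\omega\,\d G .
\ee
We write $W_n$ for the Wronskian of the monic section $\pi_n$.

In local frames $W=\pi R'-\pi'R-\pi R\,\omega'/\omega$, so $W$ has at most simple poles at the $p_j$ and no others off $\infty$. Near $\infty$,
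\be\label{Winf}
W=\big(NV'AB+AB'-A'B-mAB/z\big)\,\d z^2 .
\ee
Hence $W\in\mathcal Q$. Moreover $W\ne0$. Otherwise $G$ would be locally constant, with principal value $0$ in the hills, which contradicts Assumption \ref{nontrivial}.

Call the pair $(n,N)$ \emph{tame} if $n\ge g$ or $\|\vartheta\|\ge\e^{-N}$.
\begin{lemma}\label{lemR}
For tame pairs, $|R|\le\e^{CN}\|\pi\|$ on each compact subset of $\CC\setminus\{\infty\}$. For $|z|\ge r_0$ we have $|A|\le\e^{CN}\|\pi\|\,|z|^{n+1}$. Given $M$, for every sufficiently large $\rho$ and all large $N$,
\be\label{maxB}
\sup_{|z|\ge\rho}|z^{n+2}B|\le\max_{|z|=\rho}|z^{n+2}B|+\e^{-MN}\|\pi\| .
\ee
\end{lemma}
{\bf Proof.} The bound for $A$ is the maximum principle.

If $\|\vartheta\|\ge\e^{-N}$, then $R$ is the integral of $\pi\omega$ against the kernel \eqref{kernel}. Since $\Im\mathbf e=O(N)$, the quotient of theta functions in that kernel is at most $\e^{CN}/\|\vartheta\|$. This gives the bound for $R$; near $\gamma$ one moves the contour slightly.

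If $n\ge g$, we regard $R$ as a section of $\mathcal K\otimes L_N^{-1}(\mathfrak a-g\infty)$, where $\mathfrak a$ is an effective divisor of degree $g$ off $\gamma$. By Jacobi inversion and compactness, $\mathfrak a$ can be chosen from a fixed finite list so that the normalized theta function of this bundle is bounded below. The same argument then applies, using the maximum principle near $\mathfrak a$.

Finally, the jump of $z^{n+2}B$ is analytic. For large $\rho$ it is at most $\e^{-(M+1)N}|z|^{-2}\|\pi\|$ in narrow sectors around the rays in $|z|\ge\rho-1$. Subtracting its Cauchy transform leaves a function holomorphic in $|z|>\rho-1$, including at $\infty$. The maximum principle gives \eqref{maxB}. \QED

\subsection{The Wronskian as the differential of the norm}
\begin{proposition}\label{propvar}
At a point of $\mathfrak B$ where $\vartheta\ne0$ and $D_n\neq0$,
\be\label{Wdh}
\|W_n\|\le C\big(N|h_n|+|\d h_n|\big),
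\ee
where $\d$ is the differential on $\mathfrak B$ and $C$ depends only on the point.
\end{proposition}
{\bf Proof.} Write $\pi=\pi_n$, and denote derivatives along $\mathfrak B$ by a dot.

\emph{Variation of $t_k$.} Near $\infty$ we have $\dot\pi=-\frac N2z^k\pi+\e^{-NV/2}O(z^n)\epsilon$. Since $\dot h_n=2\int_\gamma\dot\pi\pi\omega$, formula \eqref{res} shows that $\kappa\,\partial h_n/\partial t_k$ is $-N$ times the coefficient of $z^{-k-1}$ in $AB$. The coefficient of $z^{-1}$ in $AB$ is $\kappa h_n$. The last three terms in \eqref{Winf} add up to $-\kappa h_n(2n+3+m)z^{-2}+O(z^{-3})$. Hence the coefficients of $z^{d-2},\dots,z^{-2}$ in $W_n/\d z^2$ are bounded by the right side of \eqref{Wdh}.

\emph{Variation of the curve.} Fix a point $a$ off $\gamma$ and off the marked points. The curve $\CC\setminus\{a\}$ is affine. So a tangent vector $\xi$ to $\mathcal M$ lifts to a holomorphic vector field along $\CC\setminus\{a\}$ that is tangent to the marked sections and sends $z$ to $O(z^{-d-1})$. Near $a$ this lift differs from a holomorphic one by a meromorphic vertical field $f_\xi(w)\partial_w$. That field represents the Kodaira--Spencer class of $\xi$, up to sign.

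Let $\dot\varphi$ be the Lie derivative of the half-differential $\varphi=\pi\sqrt\omega$ along the lift. Then $\dot\varphi/\sqrt\omega$ is a holomorphic section of $L$ off $\{a,\infty\}$, and at $\infty$ it behaves like an element of $\P_{n-1}$. Near $a$ it satisfies $\dot\varphi=f_\xi\varphi'+\frac12f_\xi'\varphi+\text{holomorphic}$. Put $\psi=R/\sqrt\omega$, so that $W_n=\varphi\psi'-\psi\varphi'$. The only residue of $\psi\dot\varphi$ is at $a$, and therefore
\be
\dot h_n=2\int_\gamma\varphi\dot\varphi=\pm4\pi i\mathop{\rm res}_a\psi\big(f_\xi\varphi'+\tfrac12f_\xi'\varphi\big)=\mp2\pi i\mathop{\rm res}_af_\xi W_n .
\ee

We have now bounded finitely many linear functionals of $W_n$, and they do not depend on $n$ or $N$. It remains to see that they separate the points of $\mathcal Q$. An element killed by the first group has at most a simple pole at $\infty$. For such an element $\mathrm{res}_af_\xi W$ is the Serre pairing with the Kodaira--Spencer class. If all these pairings vanish too, then $W=0$ by Assumption \ref{complete}. \QED

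\section{Asymptotic analysis}
We use three standard facts on subharmonic functions \cite{Hor,Az}.
\begin{itemize}
\item[(S1)] On a connected surface, a sequence that is locally bounded above either tends to $-\infty$ locally uniformly or has a subsequence $u_N\to u$ in $L^1_{loc}$. In the second case the gradients converge in $L^p_{loc}$ for $p<2$, and $\limsup\max_Ku_N\le\max_Ku$ on compact sets $K$.
\item[(S2)] In that case, given $\varepsilon>0$ and a compact set, for large $N$ we have $|u_N-u|<\varepsilon$ and $u>-C_\varepsilon$ on the set, outside disks whose radii add up to less than $\varepsilon$. A path can be diverted around these disks, changing its position and length by $O(\varepsilon)$.
\item[(S3)] In a domain with non-polar complement, the maximum principle for functions bounded above is unaffected by finitely many exceptional boundary points.
\end{itemize}
The smooth metrics and the poles of $\omega$ spoil subharmonicity below only by terms of order $1/N$, which disappear in the limit. The data are fixed until Section \ref{epilogue}.

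\subsection{Uniqueness of the $S$-potential}
\begin{lemma}\label{unique}
There is at most one $S$-potential of a given mass $s>0$.
\end{lemma}
{\bf Proof.} Let $(u,\Sigma,v)$ and $(u',\Sigma',v')$ be two of them. Put $\delta=u+u'$ where both $u,u'$ are positive and $\Sigma\neq\Sigma'$, and put $\delta=|u-u'|$ elsewhere. This is a continuous function on $\CC\setminus\{\infty\}$. Checking cases gives
\[
\delta=\max\big(u'-u,\ u+v'|_\Sigma\big)\quad\text{on }\{u>0\},\qquad\delta=\max\big(u'-u,\ u+|u'|\big)\quad\text{on }\{u<0\}.
\]
On these sets $u$ is harmonic, and $|u'|=\max(u',v')$ is subharmonic. So $\delta$ is subharmonic on $\{u\ne0\}$, and by symmetry on $\{u'\neq0\}$. At the remaining points $\delta=0$, and the sub-mean inequality is trivial.

Near $\infty$ both sections are principal, so $\delta=|u-u'|$ is bounded there. Hence $\delta$ is constant. By \eqref{robin} we may assume that $u-u'=\delta$ near $\infty$.

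Every component of $\{u'\ne0\}$ reaches $\infty$, because $u'$ is harmonic on it. On such a component $u-u'$ is subharmonic, is at most $\delta$, and attains this value. Thus $u=u'+\delta$ on $\{u'\neq0\}$. This set is dense since $q'\not\equiv0$, so the identity holds everywhere. If $\delta>0$, the measure $\Delta u=\Delta u'$ is supported in $\{u=0\}\cap\{u'=0\}=\emptyset$. This contradicts $s>0$. \QED

\subsection{A priori bounds}
From now on we normalize $\pi$ by $\|W\|=1$.
\begin{lemma}\label{apriori}
For tame pairs with $N$ large, $\e^{-CN}\le\|\pi\|\le\e^{CN}$.
\end{lemma}
{\bf Proof.} Lemma \ref{lemR} and Cauchy's estimates on a fixed disk give $\|W\|\le\e^{CN}\|\pi\|^2$. This is the lower bound.

Suppose that $N^{-1}\log\|\pi\|\to+\infty$ along a sequence. By (S1) we may assume that $N^{-1}\log(|\pi|/\|\pi\|)$ converges in $L^1_{loc}$. Since $\d G=W/(\pi^2\omega)$, it follows from (S2) that the variation of $G$ along any fixed compact path, slightly diverted, tends to $0$. This is absurd if some closed curve has nonzero intersection number with $\gamma$.

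Otherwise, take a path between hills as in Assumption \ref{nontrivial}. The limit of $N^{-1}\log(|z^{-n-1}A|/\|\pi\|)$ is subharmonic at $\infty$, so it exceeds $-C\log|z|$ on most of every large circle. By Lemma \ref{lemR}, the principal branch of $G$ satisfies $|G|\le|z|^{CN}\e^{N\Re V}$ at such points. We may therefore cut the path far out in the two hills, at points where the principal value of $G$ tends to $0$. But the continuation of $G$ along the path ends on a fixed non-principal sheet. This is again a contradiction. \QED

\subsection{Identification of the limit}
\begin{proposition}\label{proplimit}
If $n/N\to s\in(0,1]$, then $\frac2N\log|\pi|$ converges in $L^1_{loc}(\CC\setminus\{\infty\})$ to an $S$-potential $u$ of mass $s$. Moreover $\frac2N\log|\pi\omega G|$ converges in $L^1_{loc}(\widetilde\CC)$ to the associated function $v$.
\end{proposition}
{\bf Proof.} By Lemma \ref{unique} it is enough to find such a limit along a subsequence of any given sequence.

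\emph{Step 1: subharmonic limits.} We may assume that $W$ converges in $\mathcal Q$. Let $\mathcal Z$ be the finite set consisting of the $p_j$ and the zeros of the limit. By Lemmas \ref{lemR} and \ref{apriori}, the two sequences in the statement are locally bounded above. Passing to a subsequence, we obtain subharmonic limits $u$ and $v$, where for the moment $v$ might be $-\infty$.

On every sheet, $W$ is a bilinear expression in $\pi$, $\pi\omega G$ and their first derivatives. So Cauchy's estimates and (S1) give
\be\label{uv}
u+v\ge0
\ee
off $\mathcal Z$, and hence everywhere. In particular $u$ and $v$ are locally bounded.

By Lemma \ref{lemR}, near $\infty$ on the principal sheet we have
\[
u\le-\Re V+2s\log|z|+C_*,\qquad v\le\Re V-2s\log|z|+C_*,
\]
with $C_*$ independent of $s$. Together with \eqref{uv} this gives, on that part of the principal sheet,
\be\label{atinf}
\big|u+\Re V-2s\log|z|\big|\le C_*,\qquad 0\le u+v\le2C_* .
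\ee

The sections $\pi\omega G$ on two sheets differ by a nonzero constant multiple of $\pi\omega$. This has two consequences. The function $\Psi=\max(u,v)$ does not depend on the sheet. Also, over a given point, $v<u$ holds on at most one sheet.

\emph{Step 2: the differential equation.} Let $w$ be a coordinate on a disk that avoids $\mathcal Z$, and write all sections as functions of $w$. The holomorphic functions $y=\pi\sqrt{\omega/W}$ and $yG$ have Wronskian $1$. They therefore solve an equation $y''=N^2q_Ny$ with $q_N$ holomorphic, and
\[
q_N=\Big(\frac{y'}{Ny}\Big)^2+\frac1{N^2}\Big(\frac{y'}y\Big)' .
\]
By (S1) the first term tends to $(\partial u)^2$ in $L^{2/3}_{loc}$. By the Poisson--Jensen formula, $(y'/y)'=-\sum_j(w-w_j)^{-2}+O(N)$ locally, with $O(N)$ zeros $w_j$. Thus the local integral of the power $2/3$ of the second term is $O(N^{-1/3})$. Since the $q_N$ are holomorphic, they converge locally uniformly. Their limit is a holomorphic quadratic differential $q=(\partial u)^2$ off $\mathcal Z\cup\{\infty\}$, and $q\not\equiv0$ by \eqref{atinf}.

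By Gronwall's inequality the functions $\frac2N\log(|y|+|y'|/N)$ are locally equi-Lipschitz. Any limit of them is at least $u$ almost everywhere, and at most $u$ by Cauchy's estimates and (S1). So $u$ is locally Lipschitz off $\mathcal Z$. The same argument applies to $v$.

A locally bounded subharmonic function has a locally square-integrable gradient. Hence $q$ has at most simple poles on $\mathcal Z$, and $u$ is continuous there too.

In a coordinate $\zeta$ with $q=\d\zeta^2$ we have $\partial u=\pm1$. Thus
\be\label{convex}
u\ \text{is locally a convex function of $\Re\zeta$, with slopes $\pm2$.}
\ee
In particular each nonempty level set of $u$ is locally a finite union of analytic arcs.

\emph{Step 3: a neighbourhood of $\infty$.} We claim that every point of $\{u>0\}$ near $\infty$ can be joined to a point where $u>C_*$, by a path that stays near $\infty$ and inside $\{u>0\}$. For $d=0$ this is clear from \eqref{atinf}.

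Let $d\ge1$. As $\rho\to\infty$, the functions $\rho^{-d}u(\rho z)$ tend to $-\Re(t_dz^d)$ uniformly on annuli. Their gradients converge by (S1), so $q=(V'/2)^2(1+o(1))\,\d z^2$ at $\infty$. Choose $\zeta\sim-V/2$.

A point near $\infty$ where $0\le u\le C_*$ has a direction close to the side of a hill, so $|\Im\zeta|$ is large there. The curve $\Im\zeta=\text{const}$ through this point stays near $\infty$, and runs from a valley to a hill. Along it $u$ is convex and tends to $-\infty$ in the valley. Hence $u$ increases along the whole curve with slope $2$, which proves the claim.

\emph{Step 4: the set $\{u>0\}$.} Let $\Sigma$ be the set of points of $\widetilde\CC$ over $\{u>0\}\setminus\mathcal Z$ at which $v<u$. It is open, and has at most one point in each fibre.

It is also relatively closed. To see this, note that $\frac2N\log|G|\to v-u$, while $\frac1N\log|\d G|\to-u$. Take a small disk in which $u>0$ and which meets $\Sigma$. By (S2), $G$ is exponentially small at some point of the disk, and $\d G$ is exponentially small along diverted paths issuing from that point. Hence $v-u$ is bounded above by a negative constant on the disk.

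By (S3), $u$ is unbounded on every component of $\{u>0\}$. So each component contains points near $\infty$ where $u>C_*$. At those points the principal sheet belongs to $\Sigma$, by \eqref{atinf}. It follows that $\Sigma$ is a section over all of $\{u>0\}$; it extends across $\mathcal Z$ because the covering is unramified. By Step 3 it is principal near $\infty$. By Assumption \ref{nontrivial} it cannot be a global section, so $\{u=0\}$ is nonempty and therefore non-polar.

On $\Sigma$ the subharmonic function $u+v$ lies between $0$ and $2u$, and it is bounded near $\infty$. By (S3) it vanishes. Hence $v=-u$ on $\Sigma$, and $\Psi=u$ on $\{u>0\}$. On the other sheets over this set we get $v=u$.

\emph{Step 5: the set $\{u\le0\}$.} Every zero of $u$ is a limit of points where $u>0$, by the maximum principle. So $\Psi=0$ on $\{u=0\}\setminus\mathcal Z$, by continuity. On $\{u<0\}$ the function $\Psi+u$ is subharmonic and vanishes on the boundary off $\mathcal Z$. It is bounded above by \eqref{atinf}. Thus $\Psi\le-u$ by (S3). With \eqref{uv} this gives $v=-u=|u|$ on every sheet over $\{u\le0\}$.

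Finally, suppose that $q$ has a simple pole at $x$. By \eqref{convex}, $u=u(x)\pm2|\Re\zeta|$ near $x$, where $\zeta^2$ is a local coordinate. This is not harmonic, so $u(x)=0$. The set $\{u\neq0\}$ is then connected near $x$. Hence either $u$ or one branch of $v$ equals $-2|\Re\zeta|$, which is not subharmonic. So $q$ has no poles off $\infty$, and $u$ is an $S$-potential. \QED

\noindent{\bf Proof of Theorem \ref{thmzeros}.} For $n\ge g$ we have $\dim\P_n=\dim\P_{n-1}+1$, so orthogonal sections exist. Existence and uniqueness of $u_s$ follow from Proposition \ref{proplimit} and Lemma \ref{unique}, and the description of the support follows from \eqref{convex}. Taking Laplacians gives convergence of the zeros off $\infty$. No mass is lost at $\infty$, because there are at most $n+g$ zeros.

By \eqref{atinf}, $|\ell(s)|\le C_*$. For $d=0$ we have $u_s=su_1$. For $d\ge1$, now that $q$ is known to be holomorphic, the rescaling in Step 3 is uniform in $s$. It shows that
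\be\label{uniform}
u_s+\Re V-2s\log|z|\ \text{is harmonic and bounded by $C_*$ for $|z|\ge r_1$,}
\ee
with $r_1$ independent of $s$. Proposition \ref{proplimit} holds for every sequence $n/N\to s$, so a diagonal argument shows that $u_s$ is continuous in $s$ in $L^1_{loc}$. By \eqref{uniform}, so is $\ell(s)$. \QED

\subsection{The norms}
\begin{proposition}\label{propnorm}
Consider tame pairs for which $\vartheta$, $D_n$ and $D_{n+1}$ are nonzero, and put $b_n=\log(\|W_n\|/|h_n|)$. Then $\big|\log|h_n|\big|\le b_n+CN$ for large $N$. If $n/N\to s\in(0,1]$, then
\be\label{keyineq}
\big|\log|h_n|+N\ell(s)\big|\le b_n+o(N).
\ee
\end{proposition}
{\bf Proof.} Write the normalized section as $\pi=\lambda\pi_n$. Then $|\lambda|^2\|W_n\|=1$, that is, $|\lambda^2h_n|=\e^{-b_n}$. Hence
\be\label{twoways}
\log|h_n|=2\log|\lambda h_n|+b_n=-2\log|\lambda|-b_n .
\ee
By \eqref{leading} and Lemmas \ref{lemR} and \ref{apriori}, both $|\lambda|$ and $|\lambda h_n|$ are at most $\e^{CN}$. This proves the first bound.

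For the second, apply the maximum principle to $z^{-n-1}A$ on $|z|\ge\rho$, and apply \eqref{maxB} to $z^{n+2}B$ with $M$ large. Pass to the limit using Proposition \ref{proplimit} and (S1), and recall that $v=-u$ near $\infty$ on the principal sheet. Letting $\rho\to\infty$, we get from \eqref{robin}
\[
2\log|\lambda|\le N\ell(s)+o(N),\qquad 2\log|\lambda h_n|\le-N\ell(s)+o(N).
\]
Inserting these into \eqref{twoways} gives the two halves of \eqref{keyineq}. \QED

\subsection{Epilogue: the free energy}\label{epilogue}
{\bf Proof of Theorem \ref{main}.} First, no $T_n$ with $n\le N+1$ vanishes identically, at least for large $N$. For $T_0=\vartheta^2$ this follows from Lemma \ref{lemtau}. If $T_n\not\equiv0$, then $h_n=T_{n+1}/T_n$ is meromorphic. It is not identically zero, by \eqref{Wdh} and $W_n\ne0$.

Let $\mathcal B$ be a small ball in $\mathfrak B$, and put $a_n=\int_{\mathcal B}\big|\log|T_n|\big|<\infty$. The function $\log|T_n|$ is plurisubharmonic, and it is at most $CN^2$ on a much larger ball. The Riesz representation and the sub-mean inequality therefore give
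\be\label{logder}
\int_{\mathcal B}|\d\log T_n|\le C(N^2+a_n),\qquad a_n\le C\Big(N^2+\big|\log|T_n(\mathfrak t)|\big|\Big)\quad\text{for every }\mathfrak t\in\mathcal B .
\ee
By Propositions \ref{propvar} and \ref{propnorm}, each point $\mathfrak t$ has a constant $C(\mathfrak t)$ such that
\be\label{crude}
\big|\log|h_n|\big|\le C(\mathfrak t)N+\log\big(1+|\d\log h_n|\big)
\ee
whenever $N\ge C(\mathfrak t)$, $\|\vartheta\|\ge\e^{-N}$ and $T_nT_{n+1}\neq0$. Choose a set $\mathcal B_0\subset\mathcal B$ of positive measure on which one constant works.

We claim that there is a constant $C_1$ such that, for large $N$,
\be\label{boot}
a_n\le C_1N^2,\qquad 0\le n\le N+1 .
\ee
For $n=0$ this follows from \eqref{logder}, because $|\vartheta|\ge\|\vartheta\|\ge\e^{-N}$ at some point of $\mathcal B$.

Suppose that it holds up to $n\le N$. Let $\mathcal G$ be the set of points of $\mathcal B_0$ at which $\|\vartheta\|\ge\e^{-N}$, and at which $T_k\ne0$ and $|\d\log T_k|\le N^5$ for all $k\le n$. By Lemma \ref{lemtau}, \eqref{logder} and Markov's inequality, $\mathcal B_0\setminus\mathcal G$ has measure at most $C(1+C_1)N^{-2}$. So for large $N$ the set $\mathcal G$ has at least half the measure of $\mathcal B_0$.

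It follows that $\mathcal G$ contains a point where $T_{n+1}\ne0$ and $|\d\log T_{n+1}|\le C(N^2+a_{n+1})$. Sum \eqref{crude} over the degrees $0,\dots,n$ at this point, and use \eqref{logder} again. We obtain
\[
a_{n+1}\le C_2\big(N^2+\log(1+a_{n+1})\big),
\]
where $C_2$ is independent of $C_1$, $n$ and $N$. If $C_1$ was chosen large enough in terms of $C_2$, this gives $a_{n+1}\le C_1N^2$. The claim is proved.

By \eqref{logder} and \eqref{boot}, the subset of $\mathcal B$ where $|\d\log T_k|>N^5$ for some $k\le N+1$ has measure $O(N^{-2})$. Now apply the Borel--Cantelli lemma, together with Lemma \ref{lemtau} and Proposition \ref{propvar}. At almost every point, for all large $N$, we have
\[
\|\vartheta\|\ge\e^{-N},\qquad T_0\cdots T_{N+1}\ne0,\qquad b_n\le C\log N\quad(n\le N).
\]
Part 1 now follows from \eqref{keyineq}. At the same points $N^{-1}\log|h_n|$ is bounded, so dominated convergence gives
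\[
\frac1{N^2}\log|D_N|=\int_0^1\frac1N\log\big|h_{\lfloor sN\rfloor}\big|\,\d s\ \longrightarrow\ F .
\]

At these points $N^{-2}\log|\vartheta|$ also has a finite limit, because $\e^{-N}\le\|\vartheta\|\le C$ and $\mathbf e$ is affine in $N$. Thus $N^{-2}\log|T_N|$ and $N^{-2}\log|T_0|$ are plurisubharmonic, locally uniformly bounded above, and converge almost everywhere to finite limits. By compactness they converge in $L^1_{loc}$, and so does their difference. This proves part 2. Part 3 follows from the Poincar\'e--Lelong formula. \QED

\subsubsection{The elliptic curve}
{\bf Proof of Corollary \ref{corell}.} The family $(\tau,\mathscr D)$ satisfies Assumption \ref{complete}. Since $H^0(L)=0$ throughout, $D_n$ is holomorphic.

Let $K$ be either the segment $[e_2,e_3]$ or the continuum $T$, and let $g_K$ be its Green function with pole at infinity. We use the classical description of $T$ \cite{Strebel,MFR}. For non-collinear $e_j$ it consists of three analytic arcs inside their convex hull, which join them to a point $c$. In the variable $X=\wp(p)$,
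\[
(2\partial g_T)^2=Q=\frac{(X-c)\,\d X^2}{(X-e_1)(X-e_2)(X-e_3)} .
\]
The same formula holds for the segment, with $c=e_1$. So $u=g_K\circ\wp$ satisfies $(\partial u)^2=(\wp-c)\,\d p^2$ and $u=2\log|z|-\log\mathrm{cap}\,K+o(1)$.

Suppose that $\gamma$ is homologous to a cycle on $\wp^{-1}(K)$ with nonzero multiplicity on every edge. Take $\Sigma$ to be the principal sheet of that cycle. Across each edge, $v$ is then either harmonic or equal to $|u|$. Hence $u$ is the $S$-potential of mass one, and $F=\frac12\log\mathrm{cap}\,K$. It remains to decide when this happens.

Outside $\overline{\mathbb D}$ the modular function $(e_2-e_3)/(e_1-e_3)$ omits $[1,\infty)$, so $e_1\notin[e_2,e_3]$. Thus $\wp^{-1}([e_2,e_3])$ is a simple closed curve that varies continuously with $\tau$. It is homologous to $\pm\gamma$, because it is so for imaginary $\tau$. This settles the first case.

The $e_j$ are collinear exactly on the edges of the Farey tessellation. By modular covariance, in each Farey triangle the three segments $[e_j,e_k]$ lift to the three classes labelled by the cusps of the triangle. The class of $\gamma$ is labelled by the cusp $\infty$, which is not a vertex of any triangle in $\mathbb D$.

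The graph $\wp^{-1}(T)$ has two vertices and three edges, and its complement is a disk. It therefore carries a cycle homologous to $\gamma$. Its three simple cycles are homologous to the lifts of the three segments. For $\tau\in\mathbb D$ none of them is proportional to $\gamma$, so all three multiplicities are nonzero. This settles the second case.

Outside $\overline{\mathbb D}$ the function $F$ is harmonic. Suppose that it were also harmonic on an open subset of a triangle in $\mathbb D$. Moving $T$ by a smooth vector field changes $\log\mathrm{cap}\,T$, to first order, by $\Re\sum_j\dot e_j\,\mathrm{res}_{e_j}Q$; this is Schiffer's variation \cite{MFR}. Since $T$ is a minimizer and $F$ is differentiable, we get
\[
4\,\partial_\tau F=\sum_j\frac{(e_j-c)\,e_j'(\tau)}{\prod_{k\ne j}(e_j-e_k)} .
\]
The coefficient of $c$ vanishes only where the modular function is stationary, which never happens. So $c$ is holomorphic in $\tau$. The harmonic measures $\pm\frac1{\pi i}\int_c^{e_j}\sqrt Q$ of the three arcs are then holomorphic and real, hence constant.

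But in the metric $|q|$ the curve is obtained by gluing a half-infinite cylinder to the graph $\wp^{-1}(T)$. The edge lengths therefore determine the curve up to finitely many choices, which is a contradiction. Thus the support of $\d\d^cF$ is $\{\tau\in\overline{\mathbb D}\}$, and Theorem \ref{main} completes the proof. \QED

\begin{remark}
The differential $(\wp-e_1)\,\d p^2$ used in \cite{BEll} is the pull-back of $\d X^2/(4(X-e_2)(X-e_3))$. Its trajectories $q<0$ lie over confocal ellipses, so they are not recurrent for any $\tau$. What goes wrong inside $\mathbb D$ is the homology class of the critical curve.
\end{remark}

\section{Conclusion and open problems}
We have obtained the distribution of the zeros, the free energy and the distribution of the degenerate parameters, without any hypothesis on genus, reality or phase. The following questions are not settled by our method.
\begin{itemize}
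\item[-] We determine only the leading order. The lower-order terms of $D_N$, which should involve a theta function of the double cover defined by $\sqrt q$, require a steepest descent analysis.
\item[-] The weight $\omega$ is meromorphic. For a weight that is analytic only near $\gamma$, as allowed in \cite{BEll}, the Wronskian no longer lies in a finite-dimensional space.
\item[-] Theorem \ref{main} concerns families that satisfy Assumption \ref{complete}, with all the $t_k$ varying. It would be interesting to know on which subfamilies it remains true.
\item[-] The tiling problems of \cite{BGK,Kui} involve potentials with several logarithmic singularities whose strength is proportional to $N$. Such potentials are not covered here.
\end{itemize}

\appendix
\section{The max--min formula in genus $0$}\label{app}
We prove Corollary \ref{cormatrix}. The integral in \eqref{maxmin} equals $N!\,D_N$, so we must identify $F$. Let $E(s)$ be the max--min value of $I$ over measures of mass $s$. Write $U^\mu(x)=\int\log|x-y|^{-1}\d\mu(y)$.

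We use the theorem of Kuijlaars and Silva \cite{KS}, applied to $V/s$. It states that the maximum is attained on a contour $\gamma_s$ that is a finite union of $C^1$ arcs. Its equilibrium measure $\mu$ is supported on finitely many analytic arcs. Off the support, $\big(\int(x-y)^{-1}\d\mu(y)-V'(x)/2\big)^2$ is a polynomial.

We may take $\gamma_s$ to be a simple arc. Indeed, a simple arc inside it that joins the two valleys has at least the same energy. It is therefore also a maximizer, with the same equilibrium measure.

Let $\ell$ be the equilibrium constant, and put $u=\ell-2U^\mu-\Re V$. Then $u\le0$ on $\gamma_s$, with equality on the support. Take $\Sigma$ to be the principal sheet of $\gamma_s$.
\begin{itemize}
\item[-] Near an interior point of an arc of the support, $u=2|\Re\zeta|$, and the two sides carry different sheets of $\Sigma$. So each branch of $v$ is harmonic or equals $|u|$.
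\item[-] Off the support $u$ is harmonic. Locally each branch of $v$ equals $-u$, plus $2u$ on some of the components of $\{u>0\}$. This is subharmonic.
\item[-] The finitely many remaining points are removable.
\end{itemize}
Hence $u=u_s$, $\mu=\mu_s$ and $\ell=\ell(s)$, by Lemma \ref{unique}.

By \eqref{uniform} we can modify $\gamma_s$ inside $\{u_s\le0\}$ so that, outside a disk independent of $s$, it consists of two fixed rays. This does not change its equilibrium measure of mass $s$. Let $\nu$ be its equilibrium measure of mass $s'\in(0,1]$.

The support of $\nu$ lies in a fixed disk. Indeed, its equilibrium constant is bounded above, as one sees by averaging $2U^\nu+\Re V$ over a fixed segment of a ray. On the other hand, this constant is at least $\Re V(x)-2\log(2|x|)$ at the farthest point $x$ of the support, if $|x|\geq1$.

On a disk of diameter $\rho$ the kernel $\log(\rho/|x-y|)$ is positive definite. Expanding $I$ around $\mu_s$ therefore gives
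\[
E(s')\ge I(\nu)\ge E(s)+\int\big(2U^{\mu_s}+\Re V\big)\,\d(\nu-\mu_s)-C(s'-s)^2\ge E(s)+\ell(s)(s'-s)-C(s'-s)^2 .
\]
Exchanging $s$ and $s'$ and using the continuity of $\ell$, we find that $E'=\ell$. Finally $2E(s)=s\ell(s)+\int\Re V\d\mu_s$ tends to $0$ as $s\to0$. Hence $E(1)=\int_0^1\ell(s)\,\d s=-F$. \QED

\end{document}
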